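\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The coarse geometry of $X_p$ and $\ell_p\oplus\ell_2$]{On the coarse geometry of Rosenthal's space $X_p$ and of $\ell_p\oplus\ell_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$. We prove that a Banach space which is coarsely equivalent, or uniformly homeomorphic, to Rosenthal's space $X_p$ is linearly isomorphic to $X_p$. We also identify the Banach spaces which are coarsely equivalent to $\ell_p\oplus\ell_2$: they are the infinite dimensional complemented subspaces of $X_p$ other than $\ell_2$, $\ell_p$ and $X_p$. Consequently, $\ell_p\oplus\ell_2$ is determined by its uniform structure among spaces with an unconditional basis, and the uniqueness of its coarse structure among all spaces is equivalent to a purely linear problem.
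\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the recovery of the linear structure of some classical Banach spaces from their large scale geometry. A Banach space $Y$ has \emph{unique coarse structure} (resp. \emph{unique uniform structure}) if every Banach space coarsely equivalent (resp. uniformly homeomorphic) to $Y$ is linearly isomorphic to $Y$. Uniform homeomorphisms are coarse equivalences, so the first property implies the second. Definitions are collected in Section \ref{SecPrelim}.

In \cite{JLS96}, W. Johnson, J. Lindenstrauss and G. Schechtman proved that $\ell_p$ has unique uniform structure for $1<p<\infty$, and that so does $\ell_p\oplus\ell_q$ when $p,q\in(1,2)$ or $p,q\in(2,\infty)$. N. Kalton and L. Randrianarivony settled the case $p<2<q$ in \cite{KR08}, by means of a concentration inequality for maps from Hamming graphs into reflexive asymptotically uniformly smooth spaces. The monograph \cite{BaL25} gives a recent account of this theory. These results leave out sums with a Hilbertian summand.

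\begin{problem}\label{ProbMain}
Let $p\in(1,\infty)\setminus\{2\}$. Which Banach spaces are uniformly homeomorphic, or coarsely equivalent, to $\ell_p\oplus\ell_2$?
\end{problem}

By a theorem of M. Ribe, such a space is isomorphic to a complemented subspace of $L_p$. It was shown in \cite{KR08} that $\ell_p(\ell_2)$ does not coarse Lipschitz embed into $\ell_p\oplus\ell_2$. The main remaining candidate is the space $X_p$ of H. Rosenthal \cite{Ros70}. If $p<2$, then $X_p$ contains $\ell_r$ for $p<r<2$, and \cite{KR08} rules it out. If $p>2$, however, each of $X_p$ and $\ell_p\oplus\ell_2$ embeds linearly into the other. Hence no concentration inequality, nor any other property which passes to subspaces, can tell them apart. Our first result separates $X_p$ from every other Banach space.

\begin{thm}\label{ThmXp}
Let $p\in(1,\infty)\setminus\{2\}$. Every Banach space which is coarsely equivalent to $X_p$ is linearly isomorphic to $X_p$. In particular, $X_p$ has unique uniform structure, and it is not uniformly homeomorphic to $\ell_p\oplus\ell_2$.
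\end{thm}

Our second result describes the coarse class of $\ell_p\oplus\ell_2$ in linear terms.

\begin{thm}\label{ThmSum}
Let $p\in(1,\infty)\setminus\{2\}$ and let $X$ be a Banach space. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is coarsely equivalent to $\ell_p\oplus\ell_2$.
\item $X$ is isomorphic to an infinite dimensional complemented subspace of $X_p$, and it is isomorphic to none of $\ell_2$, $\ell_p$ and $X_p$.
\end{enumerate}
\end{thm}

W. Johnson and E. Odell proved in \cite{JO81} that $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ and $X_p$ are the only complemented subspaces of $X_p$ with an unconditional basis. This gives two corollaries.

\begin{cor}\label{CorUnc}
Let $p\in(1,\infty)\setminus\{2\}$. A Banach space with an unconditional basis which is uniformly homeomorphic, or coarsely equivalent, to $\ell_p\oplus\ell_2$ is linearly isomorphic to $\ell_p\oplus\ell_2$.
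\end{cor}

\begin{cor}\label{CorEquiv}
Let $p\in(1,\infty)\setminus\{2\}$. Then $\ell_p\oplus\ell_2$ has unique coarse structure if and only if every complemented subspace of $X_p$ has an unconditional basis. In particular, the answer is the same for $p$ and for its conjugate exponent.
\end{cor}

As far as we know, it is open whether the hypothesis of an unconditional basis can be removed from the theorem of Johnson and Odell (see also \cite{Als91}), and we do not decide this. Thus we do not prove that $\ell_p\oplus\ell_2$ has unique coarse structure among all Banach spaces. What Corollary \ref{CorEquiv} shows is that the remaining question is linear, and that it cannot be bypassed by a nonlinear argument.

The proofs have a rigid half and a flexible half. For the rigid half, recall that B. Braga transferred estimates on weakly null trees through coarse Lipschitz embeddings which are weakly sequentially continuous (see \cite{Bra18}, Section 6). A coarse equivalence need not have any weak continuity, and Theorem \ref{ThmTransfer} below serves as a substitute. It finds places where a coarse map is almost affine and sends given weakly null directions to a block sequence. The inverse map can then be linearized on that block sequence, so information about complementation is retained. The ingredients are Ramsey stabilization as in \cite{KR08}, approximation by affine maps in the spirit of \cite{BJLPS99}, the linearization technique of \cite{HM82}, and a combinatorial lemma on words.

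For the flexible half, we show that a complemented subspace of $X_p$ which is not isomorphic to $X_p$ has a quotient map onto a Hilbert space whose kernel is ``$\ell_p$-like''. We cannot split this map linearly, but truncations of the kind introduced by N. Kalton and N. Peck \cite{KP79} split it almost linearly. The approximate splittings are then glued along spheres of increasing radii, following the idea of M. Ribe \cite{Rib84} as developed by N. Kalton \cite{Kal13}.

Section \ref{SecPrelim} fixes the notation and states the results we quote. Section \ref{SecRetracts} contains the rigid half. Section \ref{SecLinear} is devoted to the linear structure of complemented subspaces of $X_p$, and Section \ref{SecAlmost} to the construction of coarse equivalences. The results above are deduced in Section \ref{SecProofs}, and Section \ref{SecProblems} lists some questions.

\section{Preliminaries}\label{SecPrelim}

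All Banach spaces are real. We write $L_p=L_p[0,1]$, and $p'$ is the conjugate exponent of $p$. Finite direct sums carry the maximum norm. We fix a nonprincipal ultrafilter $\cU$ on $\N$, and $X_\cU$ denotes the corresponding ultrapower of $X$.

\subsection{Coarse equivalences and coarse retracts}
A map $f:X\to Y$ between Banach spaces is \emph{coarse} if $\sup\{\|f(x)-f(x')\|\mid\|x-x'\|\leq1\}<\infty$. Equivalently, there is $K$ such that
\begin{equation}\label{EqCoarse}
\|f(x)-f(x')\|\leq K\|x-x'\|+K\quad\text{for all }x,x'\in X.
\end{equation}
We call $X$ a \emph{coarse retract} of $Y$ if there are coarse maps $f:X\to Y$ and $g:Y\to X$ with $\sup_x\|g(f(x))-x\|<\infty$. If moreover $\sup_y\|f(g(y))-y\|<\infty$, then $X$ and $Y$ are \emph{coarsely equivalent}. Both relations are transitive, and a complemented subspace of $Y$ is a coarse retract of $Y$.

\begin{thm}\label{ThmQuotedNonlinear}
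The following hold.
\begin{enumerate}[(i)]
\item \emph{(\cite{Rib78}, \cite{HM82})} Let $1<p<\infty$. A Banach space coarsely equivalent to a complemented subspace of $L_p$ is isomorphic to a complemented subspace of $L_p$.\footnote{This is usually stated for uniform homeomorphisms. The proof in \cite{HM82} only uses that the spaces have Lipschitz isomorphic ultrapowers, which is also true for coarsely equivalent spaces.}
\item \emph{(\cite{BL00}, Theorem 7.2)} Let $X$ be reflexive and let $G:Y\to X$ be a $K$-Lipschitz map which is linear on a closed subspace $Y_0\subset Y$. Then $G|_{Y_0}$ extends to a linear operator $Y\to X$ of norm at most $K$.
\item \emph{(\cite{Pis75})} If $Y$ is superreflexive, there are $q,C<\infty$ such that every $Y$-valued martingale $(M_l)_l$ satisfies $\sum_l\E\|M_{l+1}-M_l\|^q\leq C\sup_l\E\|M_l\|^q$.
\end{enumerate}
\end{thm}

\subsection{Rosenthal's space}
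A \emph{weight} is a measure $\nu$ on a countably infinite set $\Gamma$ with $0<\nu(\gamma)\leq1$ for all $\gamma\in\Gamma$. Note that $L_p(\nu)$ is isometric to $\ell_p$. For $p>2$, let
\[W_p(\nu)=L_p(\nu)\cap L_2(\nu),\qquad\|u\|=\max\{\|u\|_p,\|u\|_2\}.\]
The dual of this space is $L_{p'}(\nu)+L_2(\nu)$ under the pairing $\ip uv=\int uv\,d\nu$. Rosenthal proved in \cite{Ros70} that all the spaces $W_p(\nu)$ for which
\begin{equation}\label{EqRos}
\sum_{\nu(\gamma)<\eps}\nu(\gamma)=\infty\quad\text{for every }\eps>0
\end{equation}
are isomorphic to a single space $X_p$, and that $X_p$ is isomorphic to a complemented subspace of $L_p$. Taking disjoint unions of weights, we see that $X_p\cong X_p\oplus X_p$, and that $\ell_p\oplus\ell_2$ and every $W_p(\nu)$ are complemented in $X_p$. For $1<p<2$, one defines $X_p=X_{p'}^*$.

\subsection{Subspaces of $L_p$ and operators on $L_p$}

\begin{thm}\label{ThmQuotedLinear}
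Let $2<p<\infty$.
\begin{enumerate}[(i)]
\item \emph{(\cite{KaP62})} A subspace of $L_p$ which is not isomorphic to a Hilbert space contains a complemented copy of $\ell_p$.
\item \emph{(\cite{HOS11}; see also \cite{LS11})} A subspace of $L_p$ either embeds linearly into $\ell_p\oplus\ell_2$ or contains a copy of $\ell_p(\ell_2)$ which is complemented in $L_p$.
\item \emph{(\cite{JJ78})} For each operator $T$ on $L_p$, there is a surjective isometry $U$ of $L_p$ such that $UTU^{-1}$ extends to a bounded operator on $L_2$.
\item \emph{(\cite{Mau74})} For each operator $V:L_p\to\ell_2$, there is $0\leq\varphi\in L_{(p/2)'}$ such that $\|Vu\|^2\leq\int u^2\varphi$ for all $u\in L_p$.
\item \emph{(\cite{JO81})} An infinite dimensional complemented subspace of $X_p$ with an unconditional basis is isomorphic to $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$.
\end{enumerate}
\end{thm}

\section{Coarse retracts and block sequences}\label{SecRetracts}

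The aim of this section is to prove Theorem \ref{ThmTransfer} and to use it to show that certain spaces are not coarse retracts of others (see Proposition \ref{PropNotRetract}).

\begin{thm}\label{ThmTransfer}
Let $X$ and $Y$ be superreflexive. Assume that $Y$ has a $1$-unconditional basis and that $X$ is a coarse retract of $Y$. There is $K\geq1$ with the following property. Let $k\in\N$ and let $(x^1_n)_n,\ldots,(x^k_n)_n$ be normalized sequences in $X$, each dominated by the unit vector basis of $\ell_2$. Then, for each $N\in\N$, there are integers $n^N_1<\ldots<n^N_k$ and disjointly supported vectors $y^N_1,\ldots,y^N_k\in2KB_Y$ such that $x_i=(x^i_{n_i^N})_N\in X_\cU$ and $y_i=(y_i^N)_N\in Y_\cU$ satisfy the following.
\begin{enumerate}[(i)]
\item $\|\sum_ic_iy_i\|\leq K\|\sum_ic_ix_i\|$ for all $c\in\R^k$.
\item There is an operator $S:Y_\cU\to X_\cU$ with $\|S\|\leq K$ and $Sy_i=x_i$ for all $i$.
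\end{enumerate}
\end{thm}

Fix $f:X\to Y$, $g:Y\to X$ and $K\geq1$ such that both maps satisfy \eqref{EqCoarse} and $\|g(f(x))-x\|\leq K$ for all $x\in X$. Fix also $k$ and sequences as in the theorem. Let $P_N$ be the projection onto the first $N$ basis vectors of $Y$, with $P_0=0$.

\subsection{Words}
A \emph{word} is a finite sequence $w=(w_1,\ldots,w_\ell)$ of \emph{letters} $w_s\in\R^k$. Its Euclidean norm is denoted by $|w|$, and concatenation is denoted by juxtaposition. For $\bar n=(n_1<\ldots<n_\ell)$, put
\[T_{\bar n}w=\sum_{s=1}^\ell\sum_{i=1}^kw_s(i)\,x^i_{n_s}.\]
By hypothesis, there is $D$ such that $\|T_{\bar n}w\|\leq D|w|$ for all $w$ and $\bar n$.

The next lemma says that, in a suitable context, changing one letter is almost the same as moving the letters to other positions.

\begin{lemma}\label{LemWords}
Let $A\subset\R^k$ be finite and $\eps>0$. There are words $u$ and $v$ with the following property. For all $a,b\in A$, there are words $z$ and $z'$, of the same length as $uav$ and with the same sequence of nonzero letters, such that $|uav-z|\leq\eps$ and $|ubv-z'|\leq\eps$.
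\end{lemma}

\begin{proof}
If $(u,v)$ works for a pair $(a,b)$, then so does $(u'u,vv')$ for all words $u',v'$. So it suffices to extend an arbitrary $(u,v)$ in this way so that it works for one given pair $(a,b)$. Let $w=uav$ and $w'=ubv$, and let $o$ be the word of the same length consisting of zeros. For $M\in\N$, consider the concatenations
\[u'=\big(\tfrac1Mw\big)\big(\tfrac2Mw\big)\cdots\big(\tfrac MMw\big)\quad\text{and}\quad v'=\big(\tfrac MMw'\big)\cdots\big(\tfrac2Mw'\big)\big(\tfrac1Mw'\big).\]
Then $|u'wv'-ou'v'|=|w|/\sqrt M$ and $|u'w'v'-u'v'o|=|w'|/\sqrt M$. Take $M$ large, $z=ou'v'$ and $z'=u'v'o$.
\end{proof}

\subsection{Affine approximation by block sequences}

\begin{lemma}\label{LemAffine}
For each $n\in\N$, there are $\rho\geq1$, $x_0\in X$, integers $n_1<\ldots<n_k$ and disjointly supported $y_1,\ldots,y_k\in2KB_Y$ such that
\[\Big\|f\Big(x_0+\rho\sum_{i=1}^kc_ix^i_{n_i}\Big)-f(x_0)-\rho\sum_{i=1}^kc_iy_i\Big\|\leq\rho\]
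for all $c\in\Lambda:=\{-n,\ldots,n\}^k$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $1/\delta\in\N$ and $20Kk(2n+1)^k\delta\leq1$. Let $m$ be a large integer, depending only on $k$, $\delta$, $K$ and $Y$, to be specified in Step 3.

\emph{Step 1: the configuration.} We choose integers $r_m,r_{m-1},\ldots,r_1$, in this order, starting with $r_m=1/\delta$. Given $r_j$, let $u_j$ and $v_j$ be given by Lemma \ref{LemWords} for $A_j=\{0,\ldots,r_j\}^k$ and $\eps=1/D$. Put $B_j=D\max_{a\in A_j}|u_jav_j|$, and choose $r_{j-1}$ to be a multiple of $kmr_j/\delta^2$ with
\[\delta r_{j-1}\geq1+B_j+\ldots+B_m.\]
For $a=(a_1,\ldots,a_m)\in\prod_jA_j$ and successive tuples $\bar n_1<\ldots<\bar n_m$ of the appropriate lengths, write
\[x_l(a)=\sum_{j=1}^lT_{\bar n_j}(u_ja_jv_j)\quad\text{and}\quad F(a)=f(x_m(a)).\]
We claim that the tuples, and integers $0=N_0<N_1<\ldots<N_m$, can be chosen so that, for all $l$,
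\begin{align}
\|(I-P_{N_l})F(a)\|&\leq2K\delta r_l&&\text{for all }a,\label{EqTail}\\
\|P_{N_{l-1}}(F(a)-F(a'))\|&\leq5K&&\text{if }a_j=a_j'\text{ for all }j\neq l.\label{EqHead}
\end{align}

Let $\M_0=\N$. Suppose that $\bar n_1,\ldots,\bar n_{l-1}$ and an infinite set $\M_{l-1}$ have been chosen. Pick $\bar n_l$ in $\M_{l-1}$. Then pick $N_l$ so that $\|(I-P_{N_l})f(x_l(a))\|\leq1$ for the finitely many values of $a$. Since $\|x_m(a)-x_l(a)\|\leq\delta r_l-1$ whatever the later tuples are, \eqref{EqTail} follows.

If $l<m$, consider the finitely many words $\omega$ obtained by deleting the zero letters from
\[z\,(u_{l+2}a_{l+2}v_{l+2})\cdots(u_ma_mv_m),\]
where $z$ is one of the words provided by Lemma \ref{LemWords} for a pair in $A_{l+1}$. Each map $\bar n\mapsto P_{N_l}f(x_l(a)+T_{\bar n}\omega)$ is bounded and takes values in a finite dimensional space. By Ramsey's theorem, there is an infinite set $\M_l\subset\M_{l-1}$, lying after $\bar n_l$, on whose tuples all these maps have oscillation at most $1$. All later tuples are taken in $\M_l$.

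Now let $a$ and $a'$ differ only in the letter $l+1$. Replace $u_{l+1}a_{l+1}v_{l+1}$ by $z$ in $x_m(a)$, and $u_{l+1}a'_{l+1}v_{l+1}$ by $z'$ in $x_m(a')$. This moves each point by at most $1$, and hence its image by at most $2K$. The two new points are of the form $x_l(a)+T_{\bar n}\omega$ with the same $\omega$. This gives \eqref{EqHead} for $l+1$, with the bound $4K+1\leq 5K$. For $l=1$, \eqref{EqHead} is trivial. The claim is proved.

\emph{Step 2: averaged increments.} Endow $\Omega=\prod_j\{0,\ldots,r_j-1\}^k\subset\Z^{mk}$ with the uniform probability. Let $e_{j,i}$, for $j\leq m$ and $i\leq k$, be the unit vectors of $\Z^{mk}$. Note that $\|x_m(a)-x_m(a')\|\leq\|a-a'\|_1$. So the functions
\[D_{j,i}(a)=F(a+e_{j,i})-F(a),\qquad a\in\Omega,\]
are bounded by $2K$. Let $\cF_l$ be the partition of $\Omega$ into boxes which have side $r_l$ in the coordinates $(j,i)$ with $j\leq l$, and are full in the other coordinates. These partitions become finer as $l$ increases. Let $\E_l$ be the corresponding conditional expectations.

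Let $j\leq l$. By telescoping, the value of $\E_lD_{j,i}$ on a box is the average of
\[\big(F(b+r_le_{j,i})-F(b)\big)/r_l\]
over the points $b$ of the box whose $(j,i)$-coordinate is minimal. Hence \eqref{EqTail} and \eqref{EqHead} give
\begin{equation}\label{EqBlock}
\|\E_lD_{j,i}-(P_{N_l}-P_{N_{j-1}})\E_lD_{j,i}\|\leq9K\delta\quad\text{on }\Omega.
\end{equation}

\emph{Step 3: selection of scales.} Call a triple $j<l<l'$ \emph{good} if $\E\|\E_lD_{j,i}-\E_{l'}D_{j,i}\|\leq\delta$ for all $i\leq k$, and \emph{bad} otherwise. Suppose that all triples from $\{j<l_1<\ldots<l_s\}$ are bad. Theorem \ref{ThmQuotedNonlinear}(iii), applied to the $k$ martingales $(\E_{l_t}D_{j,i})_t$, gives $(s-1)\delta^q\leq kC(2K)^q$. So, by the finite Ramsey theorem, if $m$ is large enough there is a set
\[j_1<l_1<j_2<l_2<\ldots<j_k<l_k<l\]
all of whose triples are good. Put
\[e_i=e_{j_i,i},\qquad Z_i=\E_{l_i}D_{j_i,i},\qquad Z_i'=\E_lD_{j_i,i},\qquad\rho=\delta r_{l_k}.\]
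Then $\rho$ is a multiple of $r_l$, $kmr_l\leq\delta\rho$, and $\E\|Z_i-Z_i'\|\leq\delta$.

\emph{Step 4: selection of a point.} Suppose that $a$ and $a+\rho e_i$ lie in the same box of $\cF_{l_k}$. The sum $\sum_{s=0}^{\rho/r_l-1}r_lZ_i'(a+sr_le_i)$ telescopes to an average of vectors $F(b+\rho e_i)-F(b)$ with $\|b-a\|_1\leq kmr_l$. So it is within $4K\delta\rho$ of $F(a+\rho e_i)-F(a)$. Since $Z_i$ is constant on the boxes of $\cF_{l_k}$, the quantity
\[d_i(a)=\|F(a+\rho e_i)-F(a)-\rho Z_i(a)\|\]
is at most $4K\delta\rho+\sum_sr_l\|(Z_i-Z_i')(a+sr_le_i)\|$. Therefore the sum of $d_i(a)$ over all such $a$ is at most $5K\delta\rho|\Omega|$.

Write $c\cdot e=\sum_ic_ie_i$. Let $\Omega'$ be the set of all $a$ such that the points $a+\rho\,c\cdot e$, $c\in\Lambda$, lie in one box of $\cF_{l_k}$. Its probability is at least $1-2kn\delta\geq1/2$. By averaging, there is $a\in\Omega'$ such that the sum of $d_i(a+\rho\,c\cdot e)$, over all $i\leq k$ and all $c\in\Lambda$ with $c_i<n$, is at most $10Kk(2n+1)^k\delta\rho\leq\rho/2$. Following a shortest lattice path from $0$ to $c$, we get
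\[\Big\|F(a+\rho\,c\cdot e)-F(a)-\rho\sum_ic_iZ_i(a)\Big\|\leq\frac\rho2\quad\text{for all }c\in\Lambda.\]

Let $x_0=x_m(a)$, let $n_i$ be the entry of $\bar n_{j_i}$ which carries the letter $a_{j_i}$, and let $y_i=(P_{N_{l_i}}-P_{N_{j_i-1}})Z_i(a)$. These vectors are disjointly supported, because $l_i<j_{i+1}$. We have $x_m(a+\rho\,c\cdot e)=x_0+\rho\sum_ic_ix^i_{n_i}$. Since $9Kkn\delta\leq1/2$, the conclusion follows from \eqref{EqBlock}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTransfer}]
For each $N$, apply Lemma \ref{LemAffine} with $n=N^2$. Call the resulting integers and vectors $n_i^N$ and $y_i^N$, and define
\[G_N(y)=\frac{g(f(x_0)+N\rho y)-x_0}{N\rho},\qquad y\in Y.\]
Then $\|G_N(y)-G_N(y')\|\leq K\|y-y'\|+K/N$. For $c\in N^{-1}\Z^k\cap[-N,N]^k$, we have
\begin{gather*}
\Big\|\sum_ic_iy_i^N\Big\|\leq K\Big\|\sum_ic_ix^i_{n_i^N}\Big\|+\frac{2K}N,\\
\Big\|G_N\Big(\sum_ic_iy_i^N\Big)-\sum_ic_ix^i_{n_i^N}\Big\|\leq\frac{3K}N.
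\end{gather*}
The first inequality gives (i). By the second, the maps $G_N$ induce a $K$-Lipschitz map $G:Y_\cU\to X_\cU$ with $G(\sum_ic_iy_i)=\sum_ic_ix_i$ for all $c\in\R^k$. As $X_\cU$ is reflexive, (ii) follows from Theorem \ref{ThmQuotedNonlinear}(ii).
\end{proof}

\subsection{Spaces which are not coarse retracts}

\begin{prop}\label{PropNotRetract}
Let $p\in(1,\infty)\setminus\{2\}$.
\begin{enumerate}[(i)]
\item $\ell_2$ is not a coarse retract of $\ell_p$.
\item $X_p$ is not a coarse retract of $\ell_p\oplus\ell_2$.
\item $\ell_p(\ell_2)$ is not a coarse retract of $X_p$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we assume the contrary, and let $K$ be given by Theorem \ref{ThmTransfer}. Note that the theorem implies
\begin{equation}\label{EqEquiv}
\frac1{2K}\Big\|\sum_ic_ix_i\Big\|\leq\Big\|\sum_ic_iy_i^N\Big\|\leq2K\Big\|\sum_ic_ix_i\Big\|\quad\text{for all }c\in\R^k
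\end{equation}
for some $N$, whenever the $x_i$ are linearly independent. Item (i) is immediate from this.

(ii) Let $s=\max\{p,p'\}$. Realize $X_s$ as $W_s(\nu)$, where $\nu$ has infinitely many atoms of measure $1/n$ for each $n$. Fix $n$ and put $w=n^{1/s-1/2}$. The normalized indicators $(e_j)_j$ of the atoms of measure $1/n$, and their biorthogonal functionals, satisfy
\[\Big\|\sum_jc_je_j\Big\|=\max\{\|c\|_s,w\|c\|_2\},\qquad\Big\|\sum_jc_je_j^*\Big\|\leq\min\{\|c\|_{s'},w^{-1}\|c\|_2\}.\]
Let $k$ be so large that $k^{1/s}\leq w\sqrt k$. Apply Theorem \ref{ThmTransfer} with all $k$ sequences equal to $(e_j)_j$ if $p>2$, and to $(e_j^*)_j$ if $p<2$. Let $x_i^*$ be the functionals on $(X_p)_\cU$ induced by the corresponding biorthogonal vectors. Write $y_i=u_i+v_i$, with $u_i\in(\ell_p)_\cU$ and $v_i\in(\ell_2)_\cU$. Then $\|u_i\|,\|v_i\|\leq K$ and
\[k=\sum_i\ip{Su_i}{x_i^*}+\sum_i\ip{Sv_i}{x_i^*}.\]
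Each of the two sums can be estimated termwise, or through the identity
\[\sum_i\ip{Sz_i}{x_i^*}=\E\Big\langle S\sum_i\eps_iz_i,\sum_i\eps_ix_i^*\Big\rangle,\]
where the $\eps_i$ are independent random signs.

Let $p>2$. The identity bounds the first sum by $K^2k^{1/p}\sqrt k/w$. Since $\sum_i\|v_i\|^2\leq\|\sum_iy_i\|^2\leq K^2w^2k$, the second sum is at most $K\sum_i\|v_i\|\leq K^2wk$.

Let $p<2$. Since $(\sum_i\|u_i\|^p)^{1/p}\leq K\sqrt k/w$, the first sum is at most $K\sum_i\|u_i\|\leq K^2k^{1/p'}\sqrt k/w$. The identity bounds the second sum by $K^2\sqrt k\cdot w\sqrt k$.

In both cases, $1\leq K^2(k^{1/s-1/2}/w+w)$. Letting $k\to\infty$ and then $n\to\infty$, we reach a contradiction.

(iii) Let $m,n\in\N$. Apply Theorem \ref{ThmTransfer} to $n$ copies of the basis of each of the first $m$ summands of $\ell_p(\ell_2)$. We get disjointly supported vectors $(y_{i,l})_{i\leq m,l\leq n}$ in $X_p$ which satisfy \eqref{EqEquiv} with respect to the basis of $\ell_p^m(\ell_2^n)$. Take $n$ large compared with $m$ and $K$.

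Let $p>2$. For each $i$, we have $\|\sum_ly_{i,l}\|_p\leq2Kn^{1/p}<\sqrt n/(2K)$. Hence $\|\sum_ly_{i,l}\|_2\geq\sqrt n/(2K)$, and there is $l(i)$ with $\|y_{i,l(i)}\|_2\geq1/(2K)$. So
\[\frac{\sqrt m}{2K}\leq\Big\|\sum_iy_{i,l(i)}\Big\|\leq2Km^{1/p}.\]

Let $p<2$, so that $X_p=L_p(\nu)+L_2(\nu)$. For each $i$, write $\sum_ly_{i,l}=a+b$ with $\|a\|_p+\|b\|_2\leq3K\sqrt n$. Restricting to the support of $y_{i,l}$ gives $y_{i,l}=a_l+b_l$. At most $(3Km\sqrt n)^p<n/2$ indices satisfy $\|a_l\|_p>1/m$, and at most $n/4$ satisfy $\|b_l\|_2>6K$. If $l(i)$ is any other index, then
\[\frac{m^{1/p}}{2K}\leq\Big\|\sum_iy_{i,l(i)}\Big\|\leq1+6K\sqrt m.\]
In both cases we get a contradiction for large $m$.
\end{proof}

\section{Complemented subspaces of $X_p$}\label{SecLinear}

This section is linear, and $2<p<\infty$ throughout. We first put the spaces under consideration in a normal form. We then prove a dichotomy for them (see Proposition \ref{PropDich}).

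\subsection{A normal form}
The next proposition relies on the blocking technique of \cite{Joh76} and \cite{JO81}.

\begin{prop}\label{PropNormal}
Let $X$ be a complemented subspace of $L_p$ which embeds linearly into $\ell_p\oplus\ell_2$. There are a weight $\nu$ and a projection $P$, bounded on both $L_p(\nu)$ and $L_2(\nu)$, such that $X\cong P(W_p(\nu))$. In particular, $X$ is isomorphic to a complemented subspace of $X_p$.
\end{prop}

\begin{proof}
Let $P_0$ be a projection of $L_p$ onto $X$. By Theorem \ref{ThmQuotedLinear}(iii), we may assume that it is bounded on $L_2$. Let $(U,V):X\to\ell_p\oplus\ell_2$ be an embedding. Apply Theorem \ref{ThmQuotedLinear}(iv) to $VP_0$, and split $\varphi$ into a bounded function and a function of small norm. For each $\eps>0$, this gives $C_\eps$ such that $\|Vx\|\leq C_\eps\|x\|_2+\eps\|x\|_p$ on $X$. Hence, for some $C$,
\begin{equation}\label{EqSmall}
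\|x\|_p\leq C(\|Ux\|+\|x\|_2)\quad\text{for all }x\in X.
\end{equation}

Choose inductively dyadic conditional expectations $E_n$ on $L_p$ and initial coordinate projections $E_n'$ on $\ell_p$, both increasing to the identity, so that the four operators
\[(I-E_{n+1})P_0E_n,\quad E_nP_0(I-E_{n+1}),\quad(I-E'_{n+1})UP_0E_n,\quad E_n'UP_0(I-E_{n+1})\]
have norm at most $2^{-n}$. This is possible because $E_n$ and $E'_n$ have finite rank and the Haar basis is shrinking. Put $\Delta_n=E_n-E_{n-1}$ and $\Delta_n'=E_n'-E_{n-1}'$, with $E_0=0$ and $E_0'=0$. Then the norms of $\Delta_lP_0\Delta_n$ and of $\Delta_l'UP_0\Delta_n$ are summable over $|l-n|\geq2$.

Let $\nu$ be the weight whose atoms are the disjoint union, over $n$, of the dyadic intervals defining $E_n$, each with its Lebesgue measure. So $L_s(\nu)=(\bigoplus_nE_nL_s)_{\ell_s}$ for $s=2$ and $s=p$. The map $Ju=(\Delta_nu)_n$ is an isometry from $L_2$ into $L_2(\nu)$. Since $p>2$, it is also bounded from $L_p$ into $L_p(\nu)$. Its adjoint on $L_2(\nu)$ is $J'(z_n)_n=\sum_n\Delta_nz_n$, and $J'J=I$.

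Thus $P=JP_0J'$ is a bounded projection on $L_2(\nu)$. Its block matrix is tridiagonal up to a summable error, so $P$ is bounded on $L_p(\nu)$. For the same reason, $UP_0J'$ is bounded from $L_p(\nu)$ into $\ell_p$. By \eqref{EqSmall}, $P_0J'$ is bounded from $W_p(\nu)$ into $X$, and it is a left inverse of $J|_X$. So $J$ maps $X$ isomorphically onto $P(W_p(\nu))$.
\end{proof}

\subsection{A dichotomy}
Let $T$ be an operator on $L_2(\nu)$ and let $c>0$. We say that a finite nonempty set $A\subset\Gamma$ is \emph{$c$-large for $T$} if there are functions $u,v$ with $|u|,|v|\leq1_A$ and $\ip{Tu}v\geq c\nu(A)$. Fix $r\in(2,p)$. The following lemma is a variant of the Marcinkiewicz interpolation theorem.

\begin{lemma}\label{LemMarc}
Let $T$ be bounded on $L_2(\nu)$ and on $L_p(\nu)$. Assume that for each $c>0$ there is $\eta>0$ such that no set of measure at most $\eta$ is $c$-large for $T$. Then for each $\eps>0$ there is $C_\eps$ such that
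\[\|Tu\|_r\leq\eps\|u\|_r+C_\eps\|u\|_2\quad\text{for all }u\in W_r(\nu).\]
\end{lemma}

\begin{proof}
Let $u$ and $v$ be finitely supported, with $\|v\|_{r'}\leq1$. For $i\in\Z$, let $A_i$ be the set of those $\gamma$ in the support of $u$ for which $2^{i-1}<\nu(|u|\geq|u(\gamma)|)\leq2^i$. Put $u_i=1_{A_i}u$ and $\alpha_i=\|u_i\|_\infty$. Then $\nu(A_i)\leq2^i$, and the decreasing rearrangement of $|u|$ is at least $\alpha_i$ on $(0,2^{i-1})$. Hence
\[\sum_i\alpha_i^s2^i\leq4\|u\|_s^s\quad\text{for all }s\geq1.\]
Define $B_j$, $v_j$ and $\beta_j$ from $v$ in the same way. Put $a_i=\alpha_i2^{i/r}$ and $b_j=\beta_j2^{j/r'}$, so that $\|a\|_r\leq4\|u\|_r$ and $\|b\|_{r'}\leq4$.

Let $M$ bound the norm of $T$ on both spaces, and let $\theta=\min\{\frac12-\frac1r,\frac1r-\frac1p\}$. Using the $L_2$ bound if $i\leq j$ and the $L_p$ bound if $i>j$, we get
\begin{equation}\label{EqDecay}
|\ip{Tu_i}{v_j}|\leq M2^{-\theta|i-j|}a_ib_j.
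\end{equation}
By Young's inequality, we can choose $L$ so that the terms with $|i-j|>L$ contribute at most $\frac\eps2\|u\|_r$ to $\ip{Tu}v$.

Next let $c>0$, take the corresponding $\eta$, and choose $i_0$ with $2^{i_0+L+1}\leq\eta$. If $|i-j|\leq L$ and $i\leq i_0$, then $\nu(A_i\cup B_j)\leq\eta$, so
\[|\ip{Tu_i}{v_j}|\leq c\,\alpha_i\beta_j\,\nu(A_i\cup B_j)\leq c2^{L+1}a_ib_j.\]
If $c$ is small enough, these terms contribute at most $\frac\eps2\|u\|_r$.

By \eqref{EqDecay}, the remaining terms contribute at most a constant multiple of
\[\Big(\sum_{i>i_0}a_i^r\Big)^{1/r}\leq2^{i_0(1/r-1/2)}\Big(\sum_i\alpha_i^22^i\Big)^{1/2}\leq2^{i_0(1/r-1/2)+1}\|u\|_2.\]
The lemma follows by duality and density.
\end{proof}

\begin{prop}\label{PropDich}
Let $P$ be a projection which is bounded on $L_p(\nu)$ and on $L_2(\nu)$, and let $X=P(W_p(\nu))$. One of the following holds.
\begin{enumerate}[(I)]
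\item $X$ is isomorphic to $X_p$.
\item There is a closed subspace $H\subset L_2(\nu)$, with orthogonal projection $Q$, such that $Q(X)=H$ and $I-Q:X\to L_2(\nu)$ is compact.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Case 1.} Assume that there is $c>0$ with the following property: for every $\eta>0$ and every set $E$ of finite measure, there is a set of measure at most $\eta$ which is $c$-large for $P$ and disjoint from $E$. We prove (I).

Let $0<t\leq1$ and let $F$ be a finite set. Take a maximal family of pairwise disjoint $c$-large sets of measure at most $t/2$ which are disjoint from $F$. By assumption, its union has infinite measure. So finitely many of its members have a union $A$ with $t/2\leq\nu(A)\leq t$. The set $A$ is again $c$-large. Indeed, if $u_i,v_i$ are witnesses for these members and the $\eps_i$ are independent random signs, then
\[\E\Big\langle P\sum_i\eps_iu_i,\sum_i\eps_iv_i\Big\rangle\geq c\nu(A).\]
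For fixed $t$, the witnesses for $A$ tend weakly to $0$ in $L_2(\nu)$ as $F$ increases to $\Gamma$.

We can therefore choose inductively disjoint $c$-large sets $A_n$ with $\frac1{2n}\leq\nu(A_n)\leq\frac1n$, and witnesses $u_n,v_n$, such that $|\ip{Pu_n}{v_l}|$ and $|\ip{Pu_l}{v_n}|$ are as small as we wish for $l<n$. The weight $\nu'(n)=\nu(A_n)$ satisfies \eqref{EqRos}. The operators
\[Rb=\sum_nb_nu_n\quad\text{and}\quad R'z=\big(\ip z{v_n}/\nu(A_n)\big)_n\]
are contractions between $W_p(\nu')$ and $W_p(\nu)$. The diagonal entries of $R'PR$ are at least $c$, and we can arrange that its off-diagonal part has norm less than $c$. Then $R'PR$ is invertible, so $X$ contains a complemented copy of $X_p$. As $X_p\cong X_p\oplus X_p$, it follows that $X\cong X\oplus X_p$.

On the other hand, let $\nu_\infty$ be the disjoint union of infinitely many copies of $\nu$. It satisfies \eqref{EqRos}. Letting $P$ act on each copy, we get a bounded projection on $W_p(\nu_\infty)\cong X_p$ whose range $X_\infty$ satisfies $X_\infty\cong X\oplus X_\infty$. Hence $X_p\cong X\oplus X_p\cong X$.

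\emph{Case 2.} Otherwise, for each $n$ there are $\eta_n>0$ and a set $E_n$ of finite measure such that no set of measure at most $\eta_n$ disjoint from $E_n$ is $\frac1n$-large for $P$. We may remove a finite set from $E_n$, provided that we make $\eta_n$ smaller than the measure of each removed atom. So we may assume that $\nu(E_n)\leq2^{-n}$. Then $E=\bigcup_nE_n$ has finite measure, and
\[T=1_{E^c}P1_{E^c}\]
satisfies the hypothesis of Lemma \ref{LemMarc}. We prove (II).

Write $W_r=W_r(\nu)$. By interpolation, $P$ and $T$ are bounded on $W_r$. By H\"older's inequality, multiplication by $1_E$ is compact from $W_r$ into $L_2(\nu)$. Hence so are
\[P-T=1_EP+1_{E^c}P1_E\quad\text{and}\quad T-T^2=1_{E^c}P1_EP1_{E^c}.\]
If $(u_n)_n$ is weakly null in $W_r$, then $((T-T^2)u_n)_n$ is bounded in $L_r(\nu)$ and null in $L_2(\nu)$. By Lemma \ref{LemMarc}, $(T^2-T^3)u_n\to0$ in $W_r$. So $T^2-T^3$ is compact on $W_r$.

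It follows that the spectrum of the complexification of $T$ can accumulate only at $0$ and $1$. Choose a circle centered at $0$, of radius less than $1$, which misses the spectrum. Let $\Pi$ be the Riesz projection for the part of the spectrum outside this circle; it is a real operator. The image $\tau$ of $T$ in the Calkin algebra satisfies $\tau^2=\tau^3$, so its Riesz idempotent at $1$ is $\tau^2$. Thus $\Pi-T^2$ is compact on $W_r$, and
\begin{equation}\label{EqPPi}
P-\Pi:W_r\to L_2(\nu)\quad\text{is compact.}
\end{equation}

Let $H_1=\Pi(W_r)$. As $T$ is invertible on $H_1$, Lemma \ref{LemMarc} with a small $\eps$ shows that $\|h\|_r\leq C\|h\|_2$ on $H_1$, for some $C$. In particular, $H_1$ is closed in $L_2(\nu)$. By \eqref{EqPPi}, there is a closed finite codimensional subspace $H\subset H_1$ on which $\|Ph-h\|_2\leq\frac14\|h\|_2$. Let $Q$ be the orthogonal projection onto $H$. For $x\in X$,
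\[(I-Q)x=(I-Q)(P-\Pi)x+(I-Q)\Pi x,\]
and $(I-Q)\Pi$ has finite rank. So $I-Q$ is compact from $X$ into $L_2(\nu)$.

Finally, let $h\in H$ with $\|h\|_2=1$, and put $h_\lambda=1_{\{|h|\leq\lambda\}}h$. Then
\[\|h-h_\lambda\|_2\leq C^{r/2}\lambda^{1-r/2}\quad\text{and}\quad\|h_\lambda\|_p\leq\lambda^{1-2/p}.\]
So, for a value of $\lambda$ independent of $h$, the vector $x=Ph_\lambda\in X$ has norm bounded independently of $h$ and satisfies $\|Qx-h\|_2\leq\|x-h\|_2\leq1/2$. By iteration, $Q(X)=H$.
\end{proof}

\section{Almost linear maps and coarse equivalences}\label{SecAlmost}

In this section we show that alternative (II) of Proposition \ref{PropDich} produces coarse equivalences. The construction is arranged so that it applies to the dual space at the same time.

\begin{thm}\label{ThmFlexible}
Let $2<p<\infty$, and let $X$ and $H$ be as in Proposition \ref{PropDich}(II), with $H$ infinite dimensional. Then $X\oplus\ell_p$ is coarsely equivalent to $\ell_2\oplus\ell_p$, and $X^*\oplus\ell_{p'}$ is coarsely equivalent to $\ell_2\oplus\ell_{p'}$.
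\end{thm}

\subsection{Asymptotic morphisms}
All spaces in this subsection are reflexive. A map $F$ is \emph{homogeneous} if $F(\lambda x)=\lambda F(x)$ for all $x$ and all $\lambda\in\R$. For such a map, we write $\|F\|=\sup_{\|x\|\leq1}\|Fx\|$.

\begin{defi}
A homogeneous map $F:X\to Y$ with $\|F\|<\infty$ is \emph{$\eps$-linear} if there is a homogeneous map $F^\sharp:Y^*\to X^*$ such that
\[|\ip{Fx}{y^*}-\ip x{F^\sharp y^*}|\leq\eps\|x\|\|y^*\|\quad\text{for all }x\in X\text{ and }y^*\in Y^*.\]
\end{defi}

In this case $F^\sharp$ is $\eps$-linear too, with $\|F^\sharp\|\leq\|F\|+\eps$. Testing against functionals gives
\begin{align}
\|F(x+x')-Fx-Fx'\|&\leq2\eps(\|x\|+\|x'\|),\label{EqAdd}\\
\|Fx-Fx'\|&\leq(\|F\|+\eps)\|x-x'\|+\eps(\|x\|+\|x'\|).\label{EqLip}
\end{align}
If $F$ and $G$ are $\eps$-linear, then $\|F^\sharp-G^\sharp\|\leq\|F-G\|+2\eps$ when they act between the same spaces. When they can be composed, $GF$ is $(\|F\|+\|G\|+\eps)\eps$-linear, with $(GF)^\sharp=F^\sharp G^\sharp$. By H\"older's inequality, the coordinatewise map $\ell_p(X)\to\ell_p(Y)$ induced by $F$ is $\eps$-linear.

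The name in the next definition is borrowed from \cite{CH90}.

\begin{defi}
An \emph{asymptotic morphism} from $X$ to $Y$ is a family $(F_t)_{t\geq0}$ of maps $X\to Y$ for which there is $C$ such that, for all $0\leq t\leq t'$, the map $F_t$ is $Ce^{-t}$-linear, $\|F_t\|\leq C$, and
\[\|F_t-F_{t'}\|\leq C(t'-t+e^{-t}).\]
We identify $(F_t)_t$ and $(G_t)_t$ if $\sup_te^t\|F_t-G_t\|<\infty$.
\end{defi}

By \eqref{EqAdd} and \eqref{EqLip}, composition of asymptotic morphisms is well defined and distributes over addition on both sides. Bounded operators give constant asymptotic morphisms. So we may compute with asymptotic morphisms, and with matrices of them, as with operators. They act coordinatewise on $\ell_p$-sums, and $\sharp$ reverses compositions.

\begin{lemma}\label{LemGlue}
If there is an invertible asymptotic morphism from $X$ to $Y$, then $X$ and $Y$ are coarsely equivalent, and so are $X^*$ and $Y^*$.
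\end{lemma}

\begin{proof}
Let $\Phi$ and $\Psi$ be mutually inverse. There are $t_0,C\geq1$ such that $C^{-1}\|x\|\leq\|\Phi_tx\|\leq C\|x\|$ for all $t\geq t_0$ and all $x$, and similarly for $\Psi$. For $\|x\|\geq e^{t_0}$, define
\[f(x)=\|x\|\frac{\Phi_tx}{\|\Phi_tx\|},\quad\text{where }t=\log\|x\|.\]
Put $f(x)=0$ otherwise, and define $g$ from $\Psi$ in the same way.

Suppose that $\|x-x'\|\leq1$ and that both norms are at least $e^{t_0}$. The corresponding parameters satisfy $|t-t'|\leq2/\|x\|$. Since $e^{-t}\|x\|=1$, \eqref{EqLip} shows that $\|\Phi_tx-\Phi_{t'}x'\|$ is bounded by a constant. Hence so is $\|f(x)-f(x')\|$. As $f$ is bounded on bounded sets, it is coarse, and so is $g$.

If $\|x\|\geq e^{t_0}$, then $\|f(x)\|=\|x\|$, so $g(f(x))=\|x\|\Psi_t\Phi_tx/\|\Psi_t\Phi_tx\|$. This is at bounded distance from $x$, because $\|\Psi_t\Phi_tx-x\|$ is bounded. The same holds for $f\circ g$. For the duals, apply this to $\Phi^\sharp$ and $\Psi^\sharp$.
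\end{proof}

The next lemma is a form of Pe\l czy\'nski's decomposition method.

\begin{lemma}\label{LemSwindle}
Let $Q:X\to H$ and $s:H\to X$ be asymptotic morphisms. Assume that $I-Qs$ and $I-sQ$ factor through $\ell_p$ by means of asymptotic morphisms. Then there is an invertible asymptotic morphism from $X\oplus\ell_p$ to $H\oplus\ell_p$.
\end{lemma}

\begin{proof}
Write $I-Qs=\gamma\delta$ and $I-sQ=\beta\alpha$, where $\alpha$ and $\delta$ take values in $\ell_p$. Let $Z=X\oplus\ell_p$, and define
\[\tilde Q(x,y)=Qx+\gamma y\quad\text{and}\quad\tilde sh=(sh,\delta h).\]
Then $\tilde Q\tilde s=I_H$, so $\pi=I_Z-\tilde s\tilde Q$ is an idempotent with $\tilde Q\pi=0$ and $\pi\tilde s=0$. Since
\[\pi(x,y)=\big(\beta\alpha x-s\gamma y,\ y-\delta\tilde Q(x,y)\big),\]
we can write $\pi=ba$, with $a:Z\to\ell_p$ and $b:\ell_p\to Z$. Replacing $a$ by $a\pi$ and $b$ by $\pi b$, we may assume that $a\pi=a$ and $\pi b=b$. Then $e=ab$ is an idempotent on $\ell_p$ with $ea=a$ and $be=b$.

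Define $\Phi:Z\oplus\ell_p(\ell_p)\to H\oplus\ell_p(\ell_p)$, and $\Psi$ in the opposite direction, by
\begin{align*}
\Phi(z,(y_n)_n)&=\big(\tilde Qz,\ (az+(I-e)y_1,\ ey_1+(I-e)y_2,\ ey_2+(I-e)y_3,\ldots)\big),\\
\Psi(h,(y_n)_n)&=\big(\tilde sh+by_1,\ ((I-e)y_n+ey_{n+1})_n\big).
\end{align*}
The relations above give $\Psi\Phi=I$ and $\Phi\Psi=I$.
\end{proof}

\subsection{Almost linear sections}
Let $P$, $X$, $H$ and $Q$ be as in Theorem \ref{ThmFlexible}, and write $W=W_p(\nu)$. In this subsection, $C$ and the constants implicit in $O(\cdot)$ depend only on these data.

\begin{lemma}\label{LemSection}
For each $L\geq1$, there are $C/L$-linear maps
\[s:H\to X,\quad\alpha:X\to\ell_p,\quad\beta:\ell_p\to X,\quad\delta:H\to\ell_p,\quad\gamma:\ell_p\to H,\]
all of norm at most $C$, such that $\|I_H-Qs-\gamma\delta\|\leq C/L$ and $\|I_X-sQ-\beta\alpha\|\leq C/L$.
\end{lemma}

\begin{proof}
\emph{Step 1: truncations.} Let $\vartheta$ be the continuous function which equals $0$ on $[-\infty,L]$, equals $1$ on $[2L,\infty)$, and is affine in between. For $\|u\|_p=1$ and $\|v\|_{p'}=1$, put
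\[\kappa u=u\,\vartheta(\log|u|^p)\quad\text{and}\quad\kappa'v=v\,\vartheta(\log|v|^{p'}).\]
Extend these maps homogeneously to $L_p(\nu)$ and $L_{p'}(\nu)$. For $a,b>0$, we have $a^{1/p}b^{1/p'}|\log(a/b)|\leq p(a+b)$. As $\vartheta$ is $1/L$-Lipschitz, this gives
\[|\ip{\kappa u}v-\ip u{\kappa'v}|\leq\frac{2p}L\|u\|_p\|v\|_{p'}.\]
The support of $\kappa u$ has measure at most $e^{-L}$, and $|v-\kappa'v|\leq\min\{|v|,e^{2L/p'}\|v\|_{p'}\}$. Hence
\begin{equation}\label{EqThin}
\|\kappa u\|_2\leq e^{-L(1/2-1/p)}\|u\|_p\leq\frac CL\|u\|_p\quad\text{and}\quad\|v-\kappa'v\|_2\leq e^L\|v\|_{p'}.
\end{equation}

For $\varphi\in W^*$, choose homogeneously a decomposition $\varphi=v+v_2$ with $\|v\|_{p'}+\|v_2\|_2\leq2\|\varphi\|$. The estimates above show that $\kappa:L_p(\nu)\to W$ has norm at most $1$ and is $O(1/L)$-linear, with $\kappa^\sharp\varphi=\kappa'v$. Put $\tau=I-\kappa$ on $W$, and put $\hat\varphi=v-\kappa'v+v_2$. Then, for all $z\in W$,
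\begin{equation}\label{EqStar}
|\ip{\tau z}\varphi-\ip z{\hat\varphi}|\leq\frac CL\|z\|\|\varphi\|\quad\text{and}\quad\|\hat\varphi\|_2\leq2e^L\|\varphi\|.
\end{equation}

\emph{Step 2: a lifting.} Let $\eps=e^{-L}/L$. By the open mapping theorem, there is $C_0$ such that each $h\in H$ equals $Qx$ for some $x\in X$ with $\|x\|\leq C_0\|h\|$. We claim that there is a closed finite codimensional subspace $H'\subset H$ such that, for each $h\in H'$, some $x\in X$ satisfies
\[\|x\|\leq2C_0\|h\|\quad\text{and}\quad\|x-h\|_2\leq\eps\|h\|.\]
Otherwise there is an orthonormal sequence $(h_n)_n$ of counterexamples. Choose $x_n\in C_0B_X$ with $Qx_n=h_n$. We may assume that $(x_n)_n$ converges weakly to some $x$, and then $Qx=0$. By compactness, $x_n-x-h_n=(I-Q)(x_n-x)$ tends to $0$ in $L_2(\nu)$. This contradiction proves the claim.

Let $Q'$ be the orthogonal projection of $L_2(\nu)$ onto $H'$. Choose a homogeneous map $\sigma:H\to X$ with $\|\sigma\|\leq2C_0$ and $\|\sigma h-Q'h\|_2\leq\eps\|h\|$. Define
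\[s=P\tau\sigma.\]
Clearly $\|s\|\leq C$. Let $h\in B_H$ and $x^*\in B_{X^*}$, and put $\varphi=x^*\circ P$. By \eqref{EqStar},
\[\ip{sh}{x^*}=\ip{\sigma h}{\hat\varphi}+O(1/L)=\ip h{Q'\hat\varphi}+O(1/L).\]
So $s$ is $O(1/L)$-linear, with $s^\sharp x^*=Q'\hat\varphi$.

\emph{Step 3: the factorizations.} If a finite dimensional space is $\lambda$-complemented in $L_p$, then its identity factors through $\ell_p$ with constant $2\lambda$, as one sees by using conditional expectations. This applies, with a uniform $\lambda$, to Euclidean spaces and to the spans of finitely many unit vectors of $W$.

In particular, $I_H-Q'=\gamma\delta$ on $H$, for some operators $\gamma,\delta$ of norm at most $C$. For $h\in B_H$, \eqref{EqThin} gives
\[Qsh=Q\sigma h-QP\kappa\sigma h=Q'h+O(1/L).\]
This proves the first required estimate.

The operator $(I-Q')P:W\to L_2(\nu)$ is compact. So there is a finite rank coordinate projection $R$ on $W$ with $\|(I-Q')P(I-R)\|\leq\eps$. Let $x\in B_X$ and $x'=P(I-R)x$. Then $\|\sigma Qx'-x'\|_2=O(\eps)$. By \eqref{EqStar}, it follows that $\|\tau\sigma Qx'-\tau x'\|=O(1/L)$ in $W$, and hence
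\[(I-sQ)x'=x'-P\tau x'+O(1/L)=P\kappa x'+O(1/L).\]
Since $x=PRx+x'$, \eqref{EqAdd} yields
\[(I-sQ)x=(I-sQ)PRx+P\kappa P(I-R)x+O(1/L).\]
The first term factors through $R(W)$, and hence through $\ell_p$. The second factors through $L_p(\nu)$, which is isometric to $\ell_p$. In both cases the factors are $O(1/L)$-linear and have norm $O(1)$. As $\ell_p\oplus\ell_p\cong\ell_p$, this defines $\alpha$ and $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFlexible}]
For each integer $j\geq0$, let $s_j,\alpha_j,\beta_j,\delta_j,\gamma_j$ be given by Lemma \ref{LemSection} with $L=e^j$. Let $\chi_j(t)=\cos(\frac\pi2(t-j))$ if $|t-j|\leq1$, and $\chi_j(t)=0$ otherwise. So $\sum_j\chi_j(t)^2=1$ for $t\geq0$. Put
\[s^{(t)}=\sum_j\chi_j(t)^2s_j,\qquad\alpha^{(t)}x=(\chi_j(t)\alpha_jx)_j,\qquad\beta^{(t)}(y_j)_j=\sum_j\chi_j(t)\beta_jy_j,\]
where the intermediate space is $\ell_p(\ell_p)\cong\ell_p$. Define $\delta^{(t)}$ and $\gamma^{(t)}$ in the same way as $\alpha^{(t)}$ and $\beta^{(t)}$. These families are asymptotic morphisms.

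By homogeneity, $\beta^{(t)}\alpha^{(t)}=\sum_j\chi_j(t)^2\beta_j\alpha_j$, and similarly for $\gamma^{(t)}\delta^{(t)}$. Hence $I-sQ=\beta\alpha$ and $I-Qs=\gamma\delta$ as asymptotic morphisms. Since $H$ is isometric to $\ell_2$, the theorem follows from Lemmas \ref{LemSwindle} and \ref{LemGlue}.
\end{proof}

\section{The coarse classification}\label{SecProofs}

We now combine the previous sections. Throughout, $p\in(1,\infty)\setminus\{2\}$.

\begin{prop}\label{PropClasses}
Let $X$ be a Banach space which is coarsely equivalent to a complemented subspace of $X_p$. Then $X$ is isomorphic to a complemented subspace of $X_p$. Moreover, one of the following holds.
\begin{enumerate}[(i)]
\item $X$ is isomorphic to a Hilbert space, to $\ell_p$ or to $X_p$.
\item $X$ is coarsely equivalent to $\ell_p\oplus\ell_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s=\max\{p,p'\}$. Put $Z=X$ if $p>2$ and $Z=X^*$ if $p<2$. By Theorem \ref{ThmQuotedNonlinear}(i), we may regard $Z$ as a complemented subspace of $L_s$.

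Suppose that $Z$ does not embed into $\ell_s\oplus\ell_2$. By Theorem \ref{ThmQuotedLinear}(ii), $Z$ contains a complemented copy of $\ell_s(\ell_2)$. So $X$ contains a complemented copy of $\ell_p(\ell_2)$, and $\ell_p(\ell_2)$ is a coarse retract of $X_p$. This contradicts Proposition \ref{PropNotRetract}(iii).

Proposition \ref{PropNormal} therefore allows us to assume that $Z=P(W_s(\nu))$, and the first assertion follows. Assume that $Z$ is isomorphic neither to a Hilbert space nor to $X_s$. Then Proposition \ref{PropDich}(II) holds.

If $H$ is finite dimensional, the inclusion $Z\to L_2(\nu)$ is compact. Hence the norm of $Z$ is equivalent to that of $L_s(\nu)$. As $Z$ is dense in $P(L_s(\nu))$, it equals this space. So $Z$ is isomorphic to an infinite dimensional complemented subspace of $\ell_s$, and $Z\cong\ell_s$ by Pe\l czy\'nski's theorem. Thus $X\cong\ell_p$.

If $H$ is infinite dimensional, Theorem \ref{ThmFlexible} shows that $X\oplus\ell_p$ is coarsely equivalent to $\ell_2\oplus\ell_p$. By Theorem \ref{ThmQuotedLinear}(i), $Z\cong Z\oplus\ell_s$. So $X\cong X\oplus\ell_p$, and (ii) holds.
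\end{proof}

By Theorem \ref{ThmQuotedNonlinear}(i) with $p=2$, neither $X_p$ nor $\ell_p\oplus\ell_2$ is coarsely equivalent to a Hilbert space, of finite or infinite dimension. We use this in both proofs below.

\begin{proof}[Proof of Theorem \ref{ThmXp}]
Let $X$ be coarsely equivalent to $X_p$. Then $X$ is not isomorphic to a Hilbert space. If $X$ were isomorphic to $\ell_p$ or coarsely equivalent to $\ell_p\oplus\ell_2$, then $X_p$ would be a coarse retract of $\ell_p\oplus\ell_2$. This is impossible by Proposition \ref{PropNotRetract}(ii). So Proposition \ref{PropClasses} gives $X\cong X_p$. The last assertion of the theorem also follows from Proposition \ref{PropNotRetract}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSum}]
Assume (i). By Proposition \ref{PropClasses}, $X$ is isomorphic to a complemented subspace of $X_p$. It is not isomorphic to a Hilbert space, and in particular it is infinite dimensional. By Proposition \ref{PropNotRetract}(i) and (ii), it is isomorphic neither to $\ell_p$ nor to $X_p$. So (ii) holds. The converse is contained in Proposition \ref{PropClasses}.
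\end{proof}

\begin{proof}[Proof of Corollaries \ref{CorUnc} and \ref{CorEquiv}]
By duality, Theorem \ref{ThmQuotedLinear}(v) also holds for $1<p<2$. Together with Theorem \ref{ThmSum}, it gives Corollary \ref{CorUnc}.

By Theorem \ref{ThmSum}, $\ell_p\oplus\ell_2$ has unique coarse structure if and only if every infinite dimensional complemented subspace of $X_p$ is isomorphic to $\ell_2$, $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$. By Theorem \ref{ThmQuotedLinear}(v), this happens if and only if all these subspaces have unconditional bases. This condition is invariant under duality, which proves Corollary \ref{CorEquiv}.
\end{proof}

\section{Open problems}\label{SecProblems}

By Corollary \ref{CorEquiv}, the uniqueness of the coarse structure of $\ell_p\oplus\ell_2$ depends only on the linear question left by \cite{JO81}. Section \ref{SecLinear} gives this question a concrete form.

\begin{problem}
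In Proposition \ref{PropDich}(II), does $Q:X\to H$ always have a bounded linear right inverse?
\end{problem}

A positive answer would give $X\cong H\oplus\ker Q|_X$. The second summand would be complemented in $L_p$ and would embed into $\ell_p$, so it would be finite dimensional or isomorphic to $\ell_p$. Lemma \ref{LemMarc} provides the required control for every exponent $r<p$, but not at the endpoint $r=p$.

Proposition \ref{PropNotRetract}(ii) uses the simple form of the disjointly supported sequences in $\ell_p\oplus\ell_2$, and its proof does not apply to $\ell_p(\ell_2)$.

\begin{problem}
Let $p\in(1,\infty)\setminus\{2\}$. Is $X_p$ a coarse retract of $\ell_p(\ell_2)$? Does $\ell_p(\ell_2)$ have unique coarse structure?
\end{problem}

Lemma \ref{LemWords} inserts many copies of a letter without affecting the vectors which come after it. This is why Theorem \ref{ThmTransfer} deals with sequences rather than with the trees considered in \cite{Bra18}.

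\begin{problem}
If $X$ and $Y$ are coarsely equivalent superreflexive spaces, does Theorem \ref{ThmTransfer} remain true for branches of normalized weakly null trees in $X$?
\end{problem}

\end{document}
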